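\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\T{\mathbb{T}}\def\LL{\mathbb{L}}
\def\EXP{\mathbb{E}}\def\Prob{\mathbb{P}}
\def\ba{\mathbf{a}}\def\be{\mathbf{e}}\def\bk{\mathbf{k}}\def\bm{\mathbf{m}}
\def\cC{\mathcal{C}}\def\cG{\mathcal{G}}\def\cM{\mathcal{M}}\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}\def\cV{\mathcal{V}}\def\cY{\mathcal{Y}}
\def\fC{\mathfrak{C}}\def\fX{\mathfrak{X}}\def\fc{\mathfrak{c}}
\def\fm{\mathfrak{m}}\def\fz{\mathfrak{z}}
\def\eps{\varepsilon}\def\ii{\mathrm{i}}
\DeclareMathOperator{\Card}{Card}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[The Cauchy law for a random linear form.]
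{The Cauchy law for the values of a random linear form counted with equal weights.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count with equal weights the possible values of a sum of $n$ terms, each of which is one of $d+1$ random numbers. On every interval that is long compared to the mean spacing, the error term has a Cauchy limit law with an explicit logarithmic normalization. We deduce a Cauchy law for the Hardy--Littlewood problem on lattice points in a simplex in every dimension. We also extend Kesten's theorem on circle rotations to linear forms in any number of variables.
\end{abstract}

\maketitle

\section{Introduction.}
Let $d\ge2$ and let $\ba=(a_0,\dots,a_d)$ be a vector of distinct real numbers, which we call atoms. A sum of $n$ atoms has the form $\bm\cdot\ba$, where $\bm$ belongs to
$$\cM_n=\{\bm\in\Z_{\ge0}^{d+1}:\ m_0+\dots+m_d=n\}.$$
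If the summands are independent and identically distributed, then $\bm$ has a multinomial distribution. In that setting Dolgopyat and Fernando \cite{DFe} proved that, for random parameters, the error of the Edgeworth expansion multiplied by $n^{d/2}$ converges in law to a function of a random lattice. They pointed to the companion problem in which all $\bm$ have the same weight, that is, to the study of
$$N_n(z)=\Card\{\bm\in\cM_n:\ \bm\cdot\ba\le z\}.$$
The numbers $\bm\cdot\ba$ have mean spacing of order $n^{1-d}$. Counting with equal weights on this scale was analyzed by Marklof \cite{Ma}, and the case of longer intervals was left open in \cite{DFe}. In this paper we find the limit law of the error term for all longer intervals.

The role of the Edgeworth series is played by the piecewise polynomial
$$M_n(z)=\sum_{i:\,na_i\le z}\Res_{s=0}\,e^{s(z-na_i)}Q_i(s),\qquad
Q_i(s)=\frac1s\prod_{j\ne i}\frac1{1-e^{-s(a_j-a_i)}} .$$
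Its part of degree $d$ in $(n,z)$ is the volume approximation to $N_n(z)$. We study
$$\Delta_n(z)=N_n(z)-M_n(z).$$

\subsection*{The normalization}
Write $e(x)=e^{2\pi\ii x}$ and let
$$B(x)=-d!\sum_{l\ne0}\frac{e(lx)}{(2\pi\ii l)^d},\qquad \kappa=\frac{2^{d-2}\pi}{d!\,\zeta(d)} .$$
Thus $B$ is the periodic Bernoulli polynomial of degree $d$. With $U_1,U_2,\dots$ independent and uniform on $\T=\R/\Z$, put
\begin{align*}
\Gamma_1&=\EXP|B(U_1)-B(U_2)|,\\
\Gamma_2&=\EXP|B(U_1+U_3)-B(U_1)-B(U_2+U_3)+B(U_2)|,\\
\Gamma_3&=\EXP|B(U_1)-B(U_2)-B(U_3)+B(U_4)|.
\end{align*}
Given a length $\ell=\ell_n$, let $\bar\ell=\min(\ell,1)$, $\Lambda=\ln(\bar\ell n^{d-1})$ and
$$\cV_n=\Vol\Big\{x\in[0,\ln n]^{d-1}:\ \sum x_j\le\Lambda\Big\},\qquad \cV_n'=(\ln_+\ell)^{d-1}.$$
The volume $\cV_n$ has order $\Lambda^{d-1}$, and it equals $\ln^{d-1}n$ when $\ell\ge1$. We say that a number \emph{cuts} a triple of atoms if it lies strictly between the smallest and the largest of them. Finally, $\fC$ is the standard Cauchy law and $\Rightarrow$ is convergence in law.

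\begin{theorem}\label{ThMain}
Let $z_1(n)<z_2(n)$ satisfy $z_w(n)/n\to\fz_w\in\R$ for $w=1,2$, and suppose that $\ell=z_2-z_1$ satisfies $\ell n^{d-1}\to\infty$. Let $T_1(\ba)$ be the number of triples of atoms cut by exactly one of $\fz_1,\fz_2$, and let $T_2(\ba)$ be the number cut by both. If $\ba$ has an absolutely continuous distribution and $T_1+T_2>0$ almost surely, then
$$\frac{\Delta_n(z_2)-\Delta_n(z_1)}{\rho_n}\Rightarrow\fC,\qquad
\rho_n=\frac{\kappa}{d-1}\Big[T_1\Gamma_1\cV_n+T_2\big(\Gamma_2(\cV_n-\cV_n')+\Gamma_3\cV_n'\big)\Big].$$
\end{theorem}

The intervals considered in \cite{DFe} correspond to $\fz_1=\fz_2=0$. The main term $M_n(z_2)-M_n(z_1)$ then has order $\ell n^{d-1}$. So the local limit theorem with equal weights holds in probability as soon as this quantity diverges, and Theorem \ref{ThMain} gives the exact size and law of its error.

Since $\Delta_n$ vanishes to the left of $n\min a_i$, the theorem covers the distribution function as well. If $z/n\to\fz$ and $r\in[1,d]$ atoms lie below $\fz$, then
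$$\frac{\Delta_n(z)}{\frac12\kappa\Gamma_1\,r(d+1-r)\ln^{d-1}n}\Rightarrow\fC .$$
The case $r=1$ is a classical lattice point problem. For $\omega\in(0,\infty)^d$ let
$$E(t,\omega)=\Card\{\bm\in\Z_{\ge0}^d:\ \bm\cdot\omega\le t\}-\Res_{s=0}\frac{e^{st}}{s\prod_j(1-e^{-s\omega_j})} .$$

\begin{theorem}\label{ThHL}
If $\omega$ has an absolutely continuous distribution, then as $t\to\infty$
$$\frac{E(t,\omega)}{\frac d2\kappa\Gamma_1\ln^{d-1}t}\Rightarrow\fC .$$
\end{theorem}

The study of $E(t,\omega)$ began with Hardy and Littlewood \cite{HL}, who took $d=2$. Spencer \cite{Sp} showed that $E(t,\omega)=O(\ln^{d+\eps}t)$ for almost every $\omega$, and Skriganov \cite{Sk} has recently extended the Hardy--Littlewood asymptotics to higher dimensions using multiplicative Diophantine approximation. For $d=2$ the error is essentially an ergodic sum over a rotation, which is the setting of Kesten \cite{Ke}, and our constant equals $1/(4\pi)$. We know of no earlier limit law for $d\ge3$. Note that the simplex in Theorem \ref{ThHL} is neither rotated nor translated.

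Our last application concerns linear forms modulo one. For $(x,\alpha_2,\dots,\alpha_d)\in\T^d$ and $0<\ell<1$ let
$$D_n=\Card\Big\{\bm\in\{0,\dots,n-1\}^{d-1}:\ x+\sum_{j=2}^d m_j\alpha_j\in[0,\ell)\bmod1\Big\}-\ell n^{d-1}.$$
For $\gamma\in\R$ let $\fm_\gamma$ be the limit distribution of $k\gamma$ modulo one, where $k$ is the first coordinate of a primitive vector of $\Z^d$ chosen uniformly in a large cube. By M\"obius inversion,
\begin{equation}\label{Mgamma}
\int e(j\psi)\,d\fm_\gamma(\psi)=\zeta(d)\sum_{t\ge1:\ tj\gamma\in\Z}\frac{\mu(t)}{t^d}.
\end{equation}
This is the Lebesgue measure if $\gamma$ is irrational, and it is concentrated at $0$ only if $\gamma\in\Z$. Write $\nabla_yf=f(\cdot+y)-f$.

\begin{theorem}\label{ThMod}
Let $(x,\alpha_2,\dots,\alpha_d)$ have an absolutely continuous distribution. Suppose that either $\ell\in(0,1)$ is fixed, or $\ell\to0$ and $\ell n^{d-1}\to\infty$. Then
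$$\frac{D_n}{\kappa\Gamma\cV_n}\Rightarrow\fC,\qquad
\Gamma=\EXP\big|\nabla_\Psi\nabla_{U_2}\cdots\nabla_{U_d}B(U_1)\big|>0 .$$
Here $\Psi$ is independent of the $U_j$. It has law $\fm_\ell$ in the first case and is uniform in the second.
\end{theorem}

For $d=2$ and fixed $\ell$ this is Kesten's theorem \cite{Ke}. Its extension to linear forms was posed as a problem by Fayad and Krikorian \cite{FK}, see also \cite{DF1}. Almost sure bounds for $D_n$, in the spirit of Beck \cite{Be}, are due to Wu \cite{Wu}.

The logarithms have a simple explanation. The Fourier transform of the counting measure is large at the frequencies $s$ for which the points $sa_i$ are close to each other modulo one. Such a resonance contributes about $1/(k\theta_2\cdots\theta_d)$, where $k$ is an integer of the order of $s$ and the $\theta_j$ are small denominators. With multinomial weights only $|\theta_j|\approx n^{-1/2}$ matter, and all resonances belong to one renormalized lattice. With equal weights each $|\theta_j|$ may be anywhere between $1/n$ and $1$. There are about $\Lambda^{d-1}$ possible shapes, and they turn out to be asymptotically independent.

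We take the decomposition into resonant intervals from \cite{DFe}. The passage from a Poisson law for small denominators to a Cauchy law follows Kesten \cite{Ke} and Dolgopyat and Fayad \cite{DF2}. The latter paper treats toral translations and boxes, and it deforms the box by a random matrix so that the relevant lattices have a density on $SL_d(\R)/SL_d(\Z)$. Here there are only $d-1$ parameters governing the resonances. Moreover, each edge of the simplex has its own small denominators, and those of different edges are strongly dependent. We show that they come in groups attached to triples of atoms, and we prove the independence of these groups by moving one atom at a time. The argument is elementary and uses no mixing on the space of lattices.

The paper is arranged as follows. Section \ref{ScChange} introduces coordinates for the resonances and states the Poisson limit theorem for them, Theorem \ref{ThPois}. In Section \ref{ScCut} we discard the weak resonances, and in Section \ref{ScRes} we compute the contribution of the remaining ones. Theorems \ref{ThMain} and \ref{ThHL} are deduced in Section \ref{ScCauchy}, and Theorem \ref{ThMod} in Section \ref{ScMod}. Sections \ref{ScCorr} and \ref{ScPois} contain the proof of Theorem \ref{ThPois}.

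Throughout, $\|x\|$ is the distance from $x$ to $\Z$ and $\hat f(s)=\int f(z)e(-sz)\,dz$. Constants never depend on $n$. They depend on the parameter $\delta$ of Section \ref{ScCut} only when this is indicated.

\section{Change of variables.}\label{ScChange}
Every density is an $L^1$ limit of convex combinations of smooth densities with small supports, and the atoms may be relabeled. So we assume that $\ba$ has a smooth density $\varrho$ with compact support in $\{a_0<\dots<a_d\}$, and that each $a_i-\fz_w$ has a constant nonzero sign on this support. It suffices to prove our limit theorems along a subsequence of an arbitrary subsequence. Hence we also assume that
$$\frac{\ln n}{\Lambda}\to\tau\in\Big[\frac1{d-1},\infty\Big],\qquad \frac{\ln_+\ell}{\Lambda}\to\tau'\in[0,\tau].$$
We put $R=\Lambda^{d-1}$.

A \emph{chart} is an ordering $\sigma=(i_0,\dots,i_d)$ of $\{0,\dots,d\}$ with $i_0<i_1$. In this chart we write
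$$\beta=a_{i_1}-a_{i_0},\qquad \alpha_j=\frac{a_{i_j}-a_{i_0}}{\beta}\quad(2\le j\le d).$$
The vector $\alpha$ modulo one has a bounded density on $\T^{d-1}$. For $\bk$ in the lattice $\LL=\Z^{d+1}/\Z(1,\dots,1)$ we write
$$k=k_{i_1}-k_{i_0},\qquad p_j=k_{i_j}-k_{i_0},\qquad \bar s=k/\beta,\qquad \theta_j=k\alpha_j-p_j .$$
The map $\bk\mapsto(k,p)$ identifies $\LL$ with $\Z^d$. The line through the points $(a_{i_0},k_{i_0})$ and $(a_{i_1},k_{i_1})$ has slope $\bar s$, and $\theta_j$ is its height above the point $(a_{i_j},k_{i_j})$.

A chart is \emph{principal} if $i_0<i_1<i_2$. Its \emph{companions} are the three charts with the same $i_3,\dots,i_d$. Those beginning with $(i_0,i_1,i_2)$ and $(i_1,i_2,i_0)$ are called \emph{short}, and the one beginning with $(i_0,i_2,i_1)$ is called \emph{long}. Every chart is a companion of exactly one principal chart.

\begin{lemma}\label{LmChart}
Fix $\bk$ and a principal chart, and let $\Omega$ be the value of $\beta\theta_2$ in it. Then $\beta\theta_2=\Omega$ in both short companions and $\beta\theta_2=-\Omega$ in the long one. For any two companions, the difference of the slopes has exact order $|\Omega|$, and the values of $\theta_j$, $j\ge3$, differ by $O(|\Omega|)$.
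\end{lemma}

\begin{proof}
Let $b=a_{i_1}-a_{i_0}$, $b'=a_{i_2}-a_{i_1}$, $k=k_{i_1}-k_{i_0}$ and $k'=k_{i_2}-k_{i_1}$. Then $\Omega=kb'-k'b$, and the slopes are $k/b$, $k'/b'$ and $(k+k')/(b+b')$. The assertions about $\theta_2$ and the slopes follow by substitution. Any two of the three lines pass through a common point $(a_i,k_i)$, which gives the last assertion.
\end{proof}

For $k\ne0$ define
$$\xi=Rk\theta_2\cdots\theta_d,\qquad u_j=\frac{\ln(n|\theta_j|)}{\Lambda}\quad(2\le j\le d).$$
Suppose that $\theta_2\to0$ and $\theta_2/\theta_j\to0$ for $j\ge3$. Since $k\theta_2=\bar s\beta\theta_2$, Lemma \ref{LmChart} shows that a change of companion preserves the sign of $k$, and changes $k$ and the $|\theta_j|$ by bounded factors. It multiplies $\xi$ by $1+o(1)$ between the short charts, and by $-1+o(1)$ between a short chart and the long one. We also record the identity
\begin{equation}\label{SumU}
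\ln(\bar\ell|k|)=\Lambda\Big(1-\sum u_j\Big)+\ln(|\xi|/R).
\end{equation}

Let $\Sigma$ be the set of principal charts, and let
$$\cU=\Big\{0<u_2<\dots<u_d<\tau,\ \ \sum u_j<1\Big\},\qquad
\fX=\Sigma\times(\R\setminus\{0\})\times\cU\times\T^{d-1}\times\T .$$
Let $\gamma_n$ be either a constant $\gamma$, in which case we put $\fm=\fm_\gamma$, or $\gamma_n=\bar\ell\to0$, in which case $\fm$ is the Lebesgue measure.

\begin{theorem}\label{ThPois}
Let $\sigma$ range over $\Sigma$, and let $\bk$ range over the primitive vectors with $k>0$ and $u\in\cU$. Then the point process on $\fX$ formed by
$$(\sigma,\ \xi,\ u,\ n\theta\bmod1,\ k\gamma_n\bmod1)$$
converges in law, in the vague topology, to the Poisson process with intensity
$$d\Pi=\frac{2^{d-2}}{\zeta(d)}\,d\sigma\,d\xi\,du\,d\vartheta\,d\fm(\psi),$$
where $d\sigma$ is the counting measure.
\end{theorem}

The last two coordinates are needed only for Theorem \ref{ThMod}.

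\section{Cut off.}\label{ScCut}
In a chart $\sigma$ we identify an integer $k\ne0$ with the vector of $\LL$ for which $p_j$ is the integer nearest to $k\alpha_j$. Define
\begin{align*}
A^0_\sigma(k)&=\min\Big(\bar\ell,\frac1{|k|}\Big)\prod_{j=2}^d\min\Big(n,\frac1{|\theta_j|}\Big),\\
A_\sigma(k)&=\min\Big(\bar\ell,\frac1{|k|}\Big)\prod_{j=2}^d\min\Big(n,\frac1{\max_{2\le j'\le j}|\theta_{j'}|}\Big)\le A^0_\sigma(k).
\end{align*}
Fix a small $\delta>0$ and let $n$ be large.

\begin{lemma}\label{LmCut}
There is an event $\cG$, depending only on the vectors $\alpha$ and having probability $1-O(\sqrt\delta)$, on which the following holds in every chart.

$(a)$ $\sum_{k\ne0}\min(A_\sigma^0(k),\delta R)^2\le\sqrt\delta R^2$.

$(b)$ If $A_\sigma^0(k)\ge\delta R$, then $A_\sigma^0(k)\le\delta^{-2}R$, and the numbers
$$\bar\ell|k|,\qquad n|\theta_j|,\qquad 1/|\theta_j|,\qquad
\max\big(|\theta_j/\theta_{j'}|,|\theta_{j'}/\theta_j|\big)\quad(j\ne j')$$
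all exceed $e^{\delta^2\Lambda}$.
\end{lemma}

\begin{proof}
Let $v_1=\lceil\ln_+(\bar\ell|k|)\rceil$, $v_j=\lceil\ln_+(n|\theta_j|)\rceil$ for $j\ge2$, and $w=v_1+\dots+v_d$. Then $A^0_\sigma(k)\asymp e^{\Lambda-w}$. If $\alpha$ is uniform on $\T^{d-1}$, so is $k\alpha$. Therefore the expected number of $k$ with a given vector $v$ is $O(e^{w-\Lambda})$. At most $(w+1)^{d-1}$ vectors $v$ have a given sum $w$. So the expectation of the sum in (a) is at most
$$C\sum_{w\ge0}(w+1)^{d-1}e^{w-\Lambda}\min(e^{\Lambda-w},\delta R)^2\le C\delta R^2,$$
because the terms decay geometrically on both sides of $w=\Lambda-\ln(\delta R)$. Markov's inequality gives (a).

In the same way, the expected number of $k$ with $A^0_\sigma(k)>\delta^{-2}R$ is $O(\delta^2)$. If one of the other inequalities in (b) fails, then one of $v_1$, $v_j$, $|v_j-\ln n|$, $|v_j-v_{j'}|$ is at most $\delta^2\Lambda+1$. For each $w\le\Lambda$ this leaves $O(\delta^2R)$ vectors $v$. Summing over $w\le\Lambda-\ln(\delta R)+C$, we find that the expected number of such $k$ with $A_\sigma^0(k)\ge\delta R$ is $O(\delta)$.
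\end{proof}

Let $\cC_\delta$ be the compact set of $(\xi,u)$ such that $\delta^3\le|\xi|\le\delta^{-2}$ and $u$ satisfies each inequality defining $\cU$ with a margin of at least $\delta^3$. A \emph{$\delta$-resonance} is a pair $(\sigma,\bk)$ with $\sigma$ principal, $\bk$ primitive, $k>0$ and $(\xi,u)\in\cC_\delta$. By Theorem \ref{ThPois} the number of $\delta$-resonances is bounded in probability.

Let $\cS$ be the set of pairs $(\sigma',l\bk)$, where $(\sigma,\bk)$ is a $\delta$-resonance, $\sigma'$ is a companion of $\sigma$, and $0<|l|\le\delta^{-2}$. Put $H=e^{\delta^4\Lambda}$. By Lemma \ref{LmChart} and \eqref{SumU}, each element of $\cS$ satisfies, in its own chart,
\begin{equation}\label{Generic}
\bar\ell|k|\ge H,\qquad n|\theta_2|\ge H,\qquad |\theta_{j+1}|\ge H|\theta_j|,\qquad |\theta_d|\le1/H .
\end{equation}
In particular it is determined by its chart and its coordinate $k$, so we denote it by $(\sigma,k)$. Also $A_\sigma(k)=1/|k\theta_2\cdots\theta_d|\le2\delta^{-3}R$ on $\cS$.

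\begin{lemma}\label{LmStrong}
On $\cG$, every pair with $A_\sigma(k)\ge\delta R$ belongs to $\cS$. Consequently
$$\sum_{(\sigma,k)\notin\cS}A_\sigma(k)^2\le C\sqrt\delta R^2 .$$
\end{lemma}

\begin{proof}
Lemma \ref{LmC}\footnote{That is, Lemma \ref{LmCut}.}(b) applies to such a pair. If the $|\theta_j|$ were not increasing, we would have $A_\sigma(k)\le e^{-\delta^2\Lambda}\delta^{-2}R<\delta R$. So they increase.

Write the corresponding vector as $l\bk$, where $\bk$ is primitive and has a positive first coordinate. Dividing by $l$ does not decrease $A^0_\sigma$, so (b) applies to $\bk$ as well. For both vectors $A_\sigma^0=R/|\xi|$. Hence $\delta^2\le|\xi(\bk)|\le|l|^{-d}\delta^{-1}$, and $|l|\le\delta^{-2}$. By (b) and \eqref{SumU}, the vector $u(\bk)$ lies in $\cU$ with margin $\delta^2-o(1)$. Lemma \ref{LmChart} now shows that $\bk$ is a $\delta$-resonance in the principal companion of $\sigma$. The last assertion follows from (a).\label{LmC}
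\end{proof}

\section{Contribution of resonant intervals.}\label{ScRes}
Let $x_i=e(-sa_i)$ and $W(s)=\sum_{\bm\in\cM_n}e(-s\,\bm\cdot\ba)$. This is the complete symmetric polynomial of degree $n$ in $x_0,\dots,x_d$, so
\begin{equation}\label{Lagrange}
W(s)=\sum_{i=0}^d\frac{x_i^{n+d}}{\prod_{j\ne i}(x_i-x_j)} .
\end{equation}
Fix $s_*>0$ such that $s_*(a_d-a_0)\le1/2$ on the support of $\varrho$.

\begin{lemma}\label{LmFourier}
The function $\Delta_n$ has compact support, and
$$\hat\Delta_n(s)=\frac{W(s)}{2\pi\ii s}\,1_{|s|\ge s_*}+O\Big(\frac1{1+|s|}\Big).$$
\end{lemma}

\begin{proof}
By \eqref{Lagrange}, $s^{-1}\sum_\bm e^{-s\bm\cdot\ba}=\sum_ie^{-sna_i}Q_i(s)$. Multiplying by $e^{sz}$ and taking residues, we get $M_n(z)=\Card\cM_n=N_n(z)$ for $z\ge na_d$. Both functions vanish for $z<na_0$.

Let $Q_i^-$ be the principal part of $Q_i$ at $0$. For $\Re s>0$ the Laplace transforms of $N_n$ and $M_n$ are $\sum_ie^{-sna_i}Q_i(s)$ and $\sum_ie^{-sna_i}Q_i^-(s)$. The formula for their difference extends to the imaginary axis. It remains to note that $(Q_i-Q_i^-)(2\pi\ii s)$ is bounded for $|s|\le s_*$, and that $Q_i^-(2\pi\ii s)=O(1/|s|)$ for $|s|\ge s_*$.
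\end{proof}

To a pair $(\sigma,k)\in\cS$ we attach the \emph{resonant interval} $I_{\sigma,k}=\{s:|s-\bar s|\le\sqrt H/n\}$.

\begin{lemma}\label{LmOutside}
Let $J$ be the set of $s$ with $|s|\ge s_*$ which lie in no resonant interval. Then
$$\frac1n\int_J\frac{|e(s\ell)-1|^2|W(s)|^2}{s^2}\,ds\le
C\Big(1+\sum_{(\sigma,k)\notin\cS}A_\sigma(k)^2+\frac1{\sqrt H}\sum_{(\sigma,k)\in\cS}A_\sigma(k)^2\Big).$$
\end{lemma}

\begin{proof}
For $S\subset\{0,\dots,d\}$ let $W_S$ be the complete symmetric polynomial of degree $n$ in the $x_i$, $i\in S$. Then
$$|W_S|\le(n+1)^{|S|-1},\qquad (x_i-x_j)W_S=x_iW_{S\setminus j}-x_jW_{S\setminus i}\quad(i,j\in S,\ i\ne j).$$
We apply the identity to a pair realizing the diameter of $\{x_i\}_{i\in S}$, and we switch to the trivial bound once this diameter is below $1/n$. By induction,
\begin{equation}\label{Majorant}
|W(s)|\le C\sum_\sigma\prod_{j=1}^d\min\Big(n,\frac1{\diam\{x_{i_0},\dots,x_{i_j}\}}\Big).
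\end{equation}
Fix $\sigma$ and let $k$ be the integer nearest to $s\beta$. If $k=0$ and $|s|\ge s_*$, all the diameters are bounded below, so this range contributes $O(1)$.

If $k\ne0$, then $s(a_{i_j}-a_{i_0})=k\alpha_j+O(\|s\beta\|)$. Thus the $j$th diameter is at least $c\max(\|s\beta\|,|\theta_2|,\dots,|\theta_j|)$. Also $|e(s\ell)-1|/|s|\le C\min(\bar\ell,1/|k|)$. So the term $\sigma$ of \eqref{Majorant}, multiplied by $|e(s\ell)-1|/|s|$, is at most $CA_\sigma(k)\min(n,\|s\beta\|^{-1})$. The square of the last factor has integral $O(n)$ over $|s\beta-k|\le1/2$. This integral becomes $O(n/\sqrt H)$ when $I_{\sigma,k}$ is removed.
\end{proof}

For $(\sigma,k)\in\cS$ let
$$f_{\sigma,k}(z)=\frac{e\big(\bar s(z-na_{i_0})\big)}{(2\pi\ii)^dk\theta_2\cdots\theta_d}\,1_{[na_{i_0},\,na_{i_1}]}(z).$$

\begin{lemma}\label{LmInside}
The resonant intervals are pairwise disjoint, and for $(\sigma,k)\in\cS$
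$$\int_\R\Big|\frac{W(s)}{2\pi\ii s}1_{I_{\sigma,k}}(s)-\hat f_{\sigma,k}(s)\Big|^2ds\le\frac{CnA_\sigma(k)^2}{\sqrt H} .$$
\end{lemma}

\begin{proof}
On $I_{\sigma,k}$ we have $x_{i_1}/x_{i_0}=e(-\beta(s-\bar s))$ and $x_{i_j}/x_{i_0}=e(-\theta_j+O(\sqrt H/n))$ for $j\ge2$. By \eqref{Generic},
\begin{equation}\label{Distances}
|x_{i_1}-x_{i_0}|=O(\sqrt H/n),\qquad |x_{i_j}-x_{i_{j'}}|\asymp|\theta_j|\quad(j\ge2,\ j'<j).
\end{equation}
So any $s\in I_{\sigma,k}$ determines the closest pair $\{i_0,i_1\}$, then $k$, and then the rest of $\sigma$. This proves disjointness.

Let $\Theta=\theta_2\cdots\theta_d$. By \eqref{Distances}, the terms of \eqref{Lagrange} with $i\notin\{i_0,i_1\}$ are $O(1/|\theta_2\Theta|)$. With $g(x)=x\prod_{j\ge2}(1-x_{i_j}/x)^{-1}$, the other two terms add up to
$$g(x_{i_0})\frac{x_{i_0}^n-x_{i_1}^n}{x_{i_0}-x_{i_1}}+x_{i_1}^n\frac{g(x_{i_0})-g(x_{i_1})}{x_{i_0}-x_{i_1}} .$$
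On the short arc joining $x_{i_0}$ and $x_{i_1}$ we have $g'=O(1/|\theta_2\Theta|)$. Moreover
$$g(x_{i_0})=\frac{x_{i_0}(1+O(H^{-1/2}))}{(2\pi\ii)^{d-1}\Theta},\qquad
x_{i_0}-x_{i_1}=2\pi\ii\beta(s-\bar s)\,x_{i_0}\big(1+O(H^{-1/2})\big).$$
On the other hand, since $n\beta\bar s$ is an integer,
$$\hat f_{\sigma,k}(s)=\frac1{(2\pi\ii)^dk\Theta}\cdot\frac{x_{i_0}^n-x_{i_1}^n}{2\pi\ii(s-\bar s)} .$$
Using $\beta\bar s=k$ and $1/|\theta_2|\le n/H$, we obtain on $I_{\sigma,k}$
$$\frac{W(s)}{2\pi\ii s}=\hat f_{\sigma,k}(s)\big(1+O(H^{-1/2})\big)+O\big(nA_\sigma(k)/H\big).$$
Finally, $|\hat f_{\sigma,k}|^2$ has integral $O(nA_\sigma(k)^2)$ over $\R$, and $O(nA_\sigma(k)^2/\sqrt H)$ over the complement of $I_{\sigma,k}$.
\end{proof}

Let $\Delta_n^\delta=\sum_{(\sigma,k)\in\cS}f_{\sigma,k}$, and put
$$X(z)=\Delta_n(z+\ell)-\Delta_n(z),\qquad X^\delta(z)=\Delta^\delta_n(z+\ell)-\Delta_n^\delta(z).$$

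\begin{proposition}\label{PrReduce}
$\displaystyle\limsup_{n\to\infty}\Prob\big(|X(z_1)-X^\delta(z_1)|>\delta^{1/8}R\big)\le C\delta^{1/4}.$
\end{proposition}

\begin{proof}
Let $\cG'=\cG\cap\{\Card\cS\le\Lambda\}$. This event depends only on the differences of the atoms, and its probability is $1-O(\sqrt\delta)-o(1)$. On $\cG'$, Plancherel's theorem and Lemmas \ref{LmStrong}--\ref{LmInside} give
$$\frac1n\int|X(z)-X^\delta(z)|^2dz\le C\sqrt\delta R^2+C+C_\delta\Lambda^2R^2H^{-1/2}\le C'\sqrt\delta R^2 .$$
Subtracting $y$ from all atoms replaces $z$ by $z+ny$ in $X$ and in $X^\delta$. Since $\varrho$ is bounded and compactly supported, integrating first in $y$ yields
$\EXP\big(1_{\cG'}|X(z_1)-X^\delta(z_1)|^2\big)\le C\sqrt\delta R^2$. Now apply Chebyshev's inequality.
\end{proof}

\section{Convergence to the Cauchy law.}\label{ScCauchy}

\begin{proof}[Proof of Theorem \ref{ThMain}]
\emph{Step 1. Grouping the terms.}
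Let
$$b_\delta(\phi)=\sum_{0<|l|\le\delta^{-2}}\frac{e(l\phi)}{(2\pi\ii l)^d}.$$
Then $b_\delta\to-B/d!$ uniformly as $\delta\to0$. Consider a $\delta$-resonance and the triple $\{a_{i_0},a_{i_1},a_{i_2}\}$ of its chart. If $\fz_w$ does not cut this triple, the resonance contributes nothing to $\Delta_n^\delta(z_w)$. Otherwise exactly two companions contribute, the long one and one of the short ones. Let $\phi'_w$ and $\phi_w$, respectively, be the values of $\bar s(z_w-na_{i_0})$ in these two charts. By Lemma \ref{LmChart},
\begin{equation}\label{Grouped}
\frac{\Delta_n^\delta(z_w)}{R}=\sum\frac{b_\delta(\phi_w)-b_\delta(\phi_w')}{\xi}+o(1)
\end{equation}
in probability, where the sum is over the $\delta$-resonances whose triple is cut by $\fz_w$.

\emph{Step 2. The phases.}
Let $\cU'=\{u\in\cU:u_2>\tau-\tau'\}$. This set is empty if $\tau'=0$, and it equals $\cU$ if $\fz_1<\fz_2$. By Theorem \ref{ThPois}, the finite configuration of $\delta$-resonances converges in law, and in the limit the vectors $u$ have a joint density. Hence, in probability:

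(i) the ratio of any two of the numbers $k$ and $|\theta_2|$, taken over all $\delta$-resonances, tends to $0$ or to $\infty$ (for the numbers $k$ use \eqref{SumU});

(ii) $\ell|\theta_2|$ tends to $\infty$ for the resonances with $u\in\cU'$, and to $0$ for the others.

If $u\notin\cU'$ and the triple is cut, then $\fz_1=\fz_2$, and $\phi_2'-\phi_1'=\phi_2-\phi_1+o(1)$ by Lemma \ref{LmChart}. For these resonances we delete $\phi_2'$ from the list of phases. We claim that, given the resonances, the remaining phases are asymptotically independent and uniform on $\T$.

Write $a_i=(a_i^*-y)/\lambda$ with $a_0^*=0$ and $a_1^*=1$. The resonances depend only on $\ba^*$. Given $\ba^*$, the pair $(y,\lambda)$ has a density which does not depend on $n$. Each phase equals $s^*(\lambda z_w+ny-na^*_{i_0})$, where $s^*=\bar s/\lambda$ depends only on $\ba^*$. So, up to a factor depending on $\ba^*$, a character of the phases has the form
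$$e\big((S_1+S_2)(\lambda z_1+ny)+S_2\lambda\ell\big),$$
where $S_w$ is an integer combination of the slopes $s^*$ used at level $w$. Recall that $z_1=O(n)$. By the Riemann--Lebesgue lemma, the conditional expectation of this character tends to $0$ provided that
\begin{equation}\label{Freq}
n|S_1+S_2|+\ell|S_2|\to\infty .
\end{equation}

For each resonance, express its two slopes through the short one, which has order $k$, and their difference, which has order $|\theta_2|$. By (i), a nontrivial combination has the order of its largest term with a nonzero coefficient. In particular it is at least $cH/n$ in absolute value.

If $\fz_1<\fz_2$, then $\ell\asymp n$, and \eqref{Freq} follows for every nontrivial character. If $\fz_1=\fz_2$, the same slopes are used at both levels, so \eqref{Freq} holds unless $S_1+S_2$ is the trivial combination. In that case $S_2$ is nontrivial, and it involves no difference of slopes with $u\notin\cU'$. Then $\ell|S_2|\to\infty$ by (ii) and because $\ell k\ge H$. The claim is proved.

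\emph{Step 3. The limit law.}
It follows that $X^\delta(z_1)/R\Rightarrow\cY_\delta=\sum Z/\xi$. The sum is over the points $(\sigma,\xi,u)$ of the Poisson process with $(\xi,u)\in\cC_\delta$. The marks $Z$ are conditionally independent and uniformly bounded, and their law depends only on $\delta$, $\sigma$ and $u$.

As $\delta\to0$, the mark converges uniformly to a variable with $\EXP|Z|=\Gamma(\sigma,u)/d!$. Here $\Gamma(\sigma,u)=0$ if the triple of $\sigma$ is not cut, and $\Gamma(\sigma,u)=\Gamma_1$ if it is cut by exactly one level. If it is cut by both, then $\Gamma(\sigma,u)=\Gamma_2$ for $u\notin\cU'$ and $\Gamma(\sigma,u)=\Gamma_3$ for $u\in\cU'$. The intensity is even in $\xi$, so
$$\ln\EXP e^{\ii t\cY_\delta}=-\frac{2^{d-2}}{\zeta(d)}\sum_{\sigma\in\Sigma}\iint_{\cC_\delta}\EXP\Big(1-\cos\frac{tZ}{\xi}\Big)\,d\xi\,du .$$
Since $\int_\R(1-\cos(v/\xi))\,d\xi=\pi|v|$, dominated convergence gives
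\begin{equation}\label{CharLim}
\lim_{\delta\to0}\ln\EXP e^{\ii t\cY_\delta}=-|t|\,\kappa\sum_{\sigma\in\Sigma}\int_\cU\Gamma(\sigma,u)\,du .
\end{equation}
Each triple belongs to $(d-2)!$ principal charts, and
$$\Vol(\cU)=\lim\frac{\cV_n}{(d-1)!\,R},\qquad \Vol(\cU')=\lim\frac{\cV_n'}{(d-1)!\,R} .$$
So the right side of \eqref{CharLim} is $-|t|\lim\rho_n/R$, and this limit of $\rho_n/R$ is positive. Proposition \ref{PrReduce} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThHL}]
We may assume that $\omega$ has compact support. Since $E(ct,c\omega)=E(t,\omega)$, we may also assume that all $\omega_j\ge2$. Put $n=\lfloor t\rfloor$ and $\omega'=n\omega/t$, so that $E(t,\omega)=E(n,\omega')$. Let $\lambda$ be uniform on $[1,2]$ and independent of $\omega$, and set
$$a_0=-\lambda,\qquad a_j=\lambda(\omega_j'-1)\quad(1\le j\le d).$$
For $\bm\in\cM_n$ we have $\bm\cdot\ba=\lambda(\sum_{j\ge1}m_j\omega_j'-n)$. For large $t$ all $\omega_j'>1$, so $\sum_{j\ge1}m_j\omega_j'\le n$ implies $\sum_{j\ge1}m_j\le n$. Hence $E(n,\omega')=\Delta_n(0)$.

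As $t\to\infty$, the law of $\ba$ converges in total variation to an absolutely continuous law. Apply Theorem \ref{ThMain} with $z_1=-3n$ and $z_2=0$. Then $\Delta_n(z_1)=0$, $T_1=d(d-1)/2$ and $T_2=0$.
\end{proof}

\section{Linear forms modulo one.}\label{ScMod}

\begin{proof}[Proof of Theorem \ref{ThMod}]
We may assume that $(x,\alpha)$ has a smooth density with compact support in $(0,1)\times\prod_{j=2}^d(j-1,j)$. Choose $a_0$ and $\beta>0$ independently, with smooth compactly supported densities. Let $a_1=a_0+\beta$ and $a_j=a_0+\beta\alpha_j$. The $(d-1)!$ charts beginning with $(0,1)$ are principal, and their coordinates are the permutations of $\alpha$. In $L^2(dx)$,
$$D_n=\sum_{k\ne0}\frac{1-e(-k\ell)}{2\pi\ii k}\prod_{j=2}^d\frac{e(n\theta_j)-1}{e(\theta_j)-1}\;e(kx).$$
The $k$th coefficient is $O(A^0_\sigma(k))$ in any of these charts, and $A_\sigma^0(k)=A_\sigma(k)$ in the chart where the $|\theta_j|$ increase.

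Let $D_n^\delta$ be the sum over those $k$ for which $(\sigma,k)\in\cS$ for some chart $\sigma$ beginning with $(0,1)$. By Lemmas \ref{LmCut} and \ref{LmStrong} and Parseval's identity,
$$\EXP\big(1_\cG|D_n-D_n^\delta|^2\big)\le C\sqrt\delta R^2 .$$
Also, in probability, $D_n^\delta/R=\sum Z/\xi+o(1)$. The sum is over the $\delta$-resonances in these charts, and
$$Z=\sum_{0<|l|\le\delta^{-2}}\frac{e(lkx)\,\big(1-e(-lk\ell)\big)\prod_j\big(e(ln\theta_j)-1\big)}{(2\pi\ii l)^d} .$$
Theorem \ref{ThPois} with $\gamma_n=\ell$ gives the joint limit law of the $\xi$, the $n\theta$ and the $k\ell$. Given $\alpha$, the phases $kx$ are asymptotically independent and uniform, by (i) of Section \ref{ScCauchy} and the Riemann--Lebesgue lemma. In the limit $\EXP|Z|\to\Gamma/d!$ as $\delta\to0$. As in \eqref{CharLim}, $D_n/R$ converges to the Cauchy law with scale $\kappa\Gamma(d-1)!\Vol(\cU)=\lim\kappa\Gamma\cV_n/R$.

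Finally, $\Gamma>0$. Indeed, the first Fourier coefficient of $\nabla_\Psi\nabla_{U_2}\cdots\nabla_{U_d}B$ is nonzero whenever $\Psi$ and all the $U_j$ are nonzero.
\end{proof}

\section{Correlations of resonances.}\label{ScCorr}
From now on $\|\cdot\|_q$ is the $L^q$ norm for the Lebesgue measure on a fixed compact neighborhood of the support of $\varrho$ in $\{a_0<\dots<a_d\}$. For a periodic function of $\alpha$ it is bounded by a constant times the $L^q(\T^{d-1})$ norm.

Fix $c>0$ and a large $C_0$. A \emph{box} is specified by a chart and by numbers $K,\eps_2,\dots,\eps_d$ such that, with $|\eps|=\prod\eps_j$,
\begin{equation}\label{Box}
K|\eps|\asymp1/R,\qquad R^3/n\le\eps_j\le n^{-c}.
\end{equation}
It consists of the vectors with $K/C_0\le k\le C_0K$ and $|\theta_j|\le C_0\eps_j$. Note that $R=O(\ln^{d-1}n)$ and $K=O(n^{d-1})$. All estimates below are uniform over boxes. The number of vectors in a box has $L^1$ norm $O(K|\eps|)=O(1/R)$.

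Our first lemma is an overlap estimate of a kind familiar from metric number theory, compare \cite{Ga} and \cite[Section 4]{BFG}.

\begin{lemma}\label{LmPairs}
Consider two boxes in the same chart, possibly equal. The number of pairs of distinct primitive vectors, one from each box, has $L^1$ norm $O(R^{-2})$.
\end{lemma}

\begin{proof}
Let the parameters be $(K,\eps)$ and $(K',\eps')$ with $K'\le K$, and let $\alpha$ be uniform on $\T^{d-1}$. Fix the first coordinates $k=gb$ and $k'=gb'$, where $\gcd(b,b')=1$. The vectors are not parallel, so $r=bp'-b'p\ne0$. Also $r=b'\theta-b\theta'$, whence $|r_j|\le C_0D_j$ with $D_j=b'\eps_j+b\eps_j'$. So the number of possible $r$ is at most $C\sum_I\prod_{j\in I}D_j$, where $I$ runs over the nonempty subsets of $\{2,\dots,d\}$.

For a given $r$, the solutions $(p,p')$ form a coset of $\{(bq,b'q):q\in\Z^{d-1}\}$. The vector $g\alpha$ is uniform on the torus. Unfolding the sum over $q$, we see that the expected number of solutions in the two boxes is at most
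$$C\prod_j\min(\eps_j/b,\ \eps_j'/b')\le C\prod_j\frac{\eps_j\eps_j'}{D_j}.$$
If $I$ is nonempty and proper, then $\prod_{j\notin I}D_j^{-1}\le\prod_{j\notin I}(b\eps_j')^{-1}\le n^{-c}/(b|\eps'|)$. So the pair $(k,k')$ contributes $O(|\eps||\eps'|+|\eps|n^{-c}/b)$.

For a given $b$ there are $O(K/b)$ values of $g$, and for each of them $O(bK'/K)$ values of $b'$. The total is therefore
$$O\big(KK'|\eps||\eps'|+K'|\eps|n^{-c}\ln n\big)=O(R^{-2}).\qedhere$$
\end{proof}

Given a box, consider the sums
\begin{equation}\label{SumF}
F=\sum_{\bk\text{ primitive}}\Phi\Big(\frac kK,\frac{\theta_2}{\eps_2},\dots,\frac{\theta_d}{\eps_d}\Big)e(k\gamma).
\end{equation}
Here $\gamma\in\R$ is arbitrary, and $\Phi$ ranges over a bounded set of $C^\infty$ functions supported in $[1/C_0,C_0]\times[-C_0,C_0]^{d-1}$. Such an $F$ is a periodic function of $\alpha$, and we write $\langle F\rangle$ for its mean over $\T^{d-1}$.

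Let $\be_i$ be the $i$th coordinate vector of $\R^{d+1}$. We call a function $G(\ba)$ \emph{$(i,h)$-regular} if $|G|\le\varrho$ and
$$\int|G(\ba+t\be_i)-G(\ba)|\,d\ba\le CR^{-4}\qquad\text{for all }|t|\le R^3h .$$
The next lemma is the source of all the independence in this paper.

\begin{lemma}\label{LmDecor}
Let $2\le j\le d$.

$(a)$ If $G$ is $(i_j,\eps_j/K)$-regular, then $\int FG\,d\ba=\langle F\rangle\int G\,d\ba+O(R^{-2})$.

$(b)$ Fix $q\in\Z^{d-1}$ with $q_j\ne0$, and let $\tilde F$ be the sum \eqref{SumF} with the extra factor $e(nq\cdot\theta)$. If $G$ is $(i_j,1/(nK))$-regular, then $\int\tilde FG\,d\ba=O(R^{-2})$.
\end{lemma}

\begin{proof}
Let $h=\eps_j/K$ in (a) and $h=1/(nK)$ in (b). Take a smooth even probability density $\varphi$ supported in $[-1,1]$, and let
$$\mathsf MF(\ba)=\int F(\ba+tR^3h\,\be_{i_j})\varphi(t)\,dt .$$
Lemma \ref{LmPairs} gives $\|F\|_2=O(1)$, and regularity gives $\|G-\mathsf MG\|_2=O(R^{-2})$. Hence $\int FG=\int(\mathsf MF)G+O(R^{-2})$, and likewise for $\tilde F$. So it suffices to show that $\mathsf MF-\langle F\rangle$ and $\mathsf M\tilde F$ have $L^1$ norm $O(R^{-2})$. Moving $a_{i_j}$ does not change $\beta$, and it changes $\alpha$ only in the coordinate $\alpha_j$. We therefore fix $\beta$ and estimate the norms in $L^1(\T^{d-1})$.

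(a) First let $S$ be the sum \eqref{SumF} taken over all vectors, primitive or not. Let $\hat\Phi$ be the Fourier transform of $\Phi$ in its last $d-1$ variables. Poisson summation in $p$ gives
$$\mathsf MS=|\eps|\sum_{q\in\Z^{d-1}}\sum_k\Phi_q\Big(\frac kK\Big)e\big(k(\gamma+q\cdot\alpha)\big),$$
where
$$\Phi_q(x)=\hat\Phi(x,\eps_2q_2,\dots,\eps_dq_d)\;\hat\varphi\big(R^3\eps_jq_jx/\beta\big).$$
The term $q=0$ equals $\langle S\rangle$. For $q\ne0$ the variable $q\cdot\alpha$ is uniform on $\T$. By Poisson summation in $k$, the inner sum then has $L^1$ norm at most $\|\hat\Phi_q\|_{L^1(\R)}\le C\|\Phi_q\|_{C^2}$, whatever the value of $K$. Since $\Phi_q$ is supported in $[1/C_0,C_0]$,
$$\|\Phi_q\|_{C^2}\le C(1+R^3\eps_j|q_j|)^{-2}\prod_{j'\ne j}(1+\eps_{j'}|q_{j'}|)^{-2}.$$
As $R^3\eps_j\le1$, the sum of these bounds over $q$ is $O(R^{-3}/|\eps|)$. Hence
\begin{equation}\label{NonPrim}
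\|\mathsf MS-\langle S\rangle\|_1=O(R^{-3}).
\end{equation}

By M\"obius inversion $F=\sum_{t\ge1}\mu(t)S_t$, where $S_t$ is the sum $S$ with parameters $K/t$, $\eps/t$ and $t\gamma$. The ratio $\eps_j/K$ is unchanged, so the proof of \eqref{NonPrim} applies to each $S_t$ with the same constant. We use this for $t\le R$. For $t>R$ we use the trivial bound $\|S_t\|_1=O(t^{-d}/R)$. Each of the two ranges contributes $O(R^{-2})$.

(b) In the integral defining $\mathsf M$, the coordinate $\theta_j$ moves with speed of order $R^3/n\le\eps_j$. So the factor $\Phi\varphi$ has bounded derivative in $t$, while $e(nq\cdot\theta)$ oscillates with frequency of order $R^3$. One integration by parts shows that the average of each term of $\tilde F$ is $O(R^{-3})$. This average vanishes unless $\bk$ lies in the box with a larger constant $C_0$. Hence $\|\mathsf M\tilde F\|_1=O(R^{-4})$.
\end{proof}

\section{The Poisson limit.}\label{ScPois}

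\begin{proof}[Proof of Theorem \ref{ThPois}]
By the criterion in terms of Laplace functionals \cite[Chapter 4]{Ka}, it suffices to show that for each continuous compactly supported $f:\fX\to[0,1]$
\begin{equation}\label{Laplace}
\EXP\prod_P\big(1-f(P)\big)\to\exp\Big(-\int f\,d\Pi\Big),
\end{equation}
where $P$ runs over the points of our process.

\emph{Step 1. Cells.}
A \emph{cell} $\fc$ is given by a principal chart and by integer powers of two $K,\eps_2,\dots,\eps_d$. It is the region $K\le k<2K$, $\eps_j\le|\theta_j|<2\eps_j$. We keep only the cells on which $(\xi,u)$ meets the projection of the support of $f$. By compactness and \eqref{SumU}, there is $c>0$ such that they satisfy \eqref{Box} and
\begin{equation}\label{Gaps}
n\eps_2\ge e^{c\Lambda},\qquad \eps_{j+1}\ge e^{c\Lambda}\eps_j,\qquad K\bar\ell\ge e^{c\Lambda}.
\end{equation}
Each $\eps_j$ takes $O(\Lambda)$ values, and the $\eps_j$ leave $O(1)$ choices for $K$. So there are $O(R)$ cells. Let $\nu_\fc$ be the number of primitive vectors in $\fc$. Then $\EXP\nu_\fc=O(1/R)$, so the expected number of points in a compact set is bounded. By uniform approximation we may therefore assume that $f$ is smooth, and that it is a trigonometric polynomial in $(\vartheta,\psi)$.

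Fix $\eta>0$ and a smooth $\chi:\R\to[0,1]$ supported in $(1,2)$ and equal to $1$ on $[1+\eta,2-\eta]$. In the chart of $\fc$ let
$$f_\fc(\bk)=f(P)\,\chi(k/K)\prod_j\chi(|\theta_j|/\eps_j),$$
where $P$ is the point corresponding to $\bk$. Define $\bar f_\fc$ in the same way, with $f$ replaced by its average over $\vartheta$. With sums and products over primitive vectors, put
$$F_\fc=\sum f_\fc,\qquad \bar F_\fc=\sum\bar f_\fc,\qquad
Y_\fc=\prod(1-f_\fc),\qquad \bar Y_\fc=\prod(1-\bar f_\fc).$$
The expected number of points affected by the cutoff $\chi$ is $O(\eta)+o(1)$. So the left side of \eqref{Laplace} is $\EXP\prod_\fc Y_\fc+O(\eta)+o(1)$. The function $\bar F_\fc$ is a finite sum of functions \eqref{SumF}, and $F_\fc-\bar F_\fc$ is a finite sum of functions $\tilde F$ as in Lemma \ref{LmDecor}(b). By Lemma \ref{LmPairs},
\begin{equation}\label{Linearize}
\EXP|Y_\fc-1+F_\fc|+\EXP|\bar Y_\fc-1+\bar F_\fc|\le2\,\EXP\,\nu_\fc(\nu_\fc-1)=O(R^{-2}).
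\end{equation}

We attach several scales to a cell. Let
$$h_\fc=\frac{\eps_2}K,\qquad h_\fc'=\frac1{nK}<h_\fc,\qquad
h_{\fc,i}=\begin{cases}\eps_2/K,&i\in\{i_0,i_1,i_2\},\\ \eps_j/K,&i=i_j,\ j\ge3.\end{cases}$$
Moving $a_i$ by $t$ changes $\theta_j$ by $O(K|t|)$ if $i\in\{i_0,i_1,i_j\}$, and does not change it otherwise. So it changes each $\theta_j/\eps_j$ by $O(|t|/h_{\fc,i})$, and each $n\theta_j$ by $O(|t|/h'_\fc)$. The expected number of vectors in a box is bounded. Hence, for small $t$,
\begin{equation}\label{Modulus}
\EXP|\bar Y_\fc(\ba+t\be_i)-\bar Y_\fc(\ba)|\le\frac{C|t|}{h_{\fc,i}},\qquad
\EXP|Y_\fc(\ba+t\be_i)-Y_\fc(\ba)|\le\frac{C|t|}{h'_\fc}.
\end{equation}
The first bound also holds for any sum \eqref{SumF} having the chart and the parameters of $\fc$.

\emph{Step 2. Pairs of cells.}
We claim that for $\fc\ne\fc'$
\begin{equation}\label{TwoCells}
\Prob(\nu_\fc\ge1,\ \nu_{\fc'}\ge1)=O(R^{-2}).
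\end{equation}
If the charts coincide, this follows from Lemma \ref{LmPairs}. Suppose that they differ. The order relations among $h_{\fc,0},\dots,h_{\fc,d}$ determine the chart of $\fc$, and by \eqref{Gaps} unequal members of this list differ by a factor of at least $R^{20}$. So there is an index $i$ for which, after exchanging the cells if necessary, $h_{\fc',i}\ge R^9h_{\fc,i}$.

Choose a companion of the chart of $\fc$ in which $i$ is not one of the first two indices. By Lemma \ref{LmChart}, the vectors of $\fc$ lie in the box with the same $K$ and $\eps$ in this companion, if $C_0$ is large. So $\nu_\fc\le F$ for a sum \eqref{SumF} in this companion, with $\Phi\ge0$ and $\gamma=0$. Similarly $\nu_{\fc'}\le F'$ for such a sum in the chart of $\fc'$. By the remark after \eqref{Modulus}, the function $G=\varrho\min(1,F')$ is $(i,h_{\fc,i})$-regular. Lemma \ref{LmDecor}(a) bounds the probability in \eqref{TwoCells} by
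$$\int FG\,d\ba\le\langle F\rangle\,\EXP F'+O(R^{-2})=O(R^{-2}).$$

\emph{Step 3. The means.}
Let $m_\fc=\langle\bar F_\fc\rangle$, so that $0\le m_\fc=O(1/R)$. Consider one of the summands $F$ of $\bar F_\fc$. It has the form \eqref{SumF} with $\gamma=j\gamma_n$ for a fixed integer $j$, and
$$\langle F\rangle=|\eps|\sum_{t\ge1}\frac{\mu(t)}{t^{d-1}}\sum_ke(jtk\gamma_n)\int\Phi(tk/K,y)\,dy .$$
The $t$th term is $O(t^{-d}/R)$. For fixed $t$ it equals $\mu(t)t^{-d}K|\eps|\int\Phi+o(1/R)$ if $jt\gamma_n\in\Z$. Otherwise it is $o(1/R)$, by Poisson summation, because $K\|jt\gamma_n\|\to\infty$ by \eqref{Gaps}. These estimates are uniform over the cells. In view of \eqref{Mgamma},
$$\langle F\rangle=\frac{K|\eps|}{\zeta(d)}\int\Phi\ \int e(j\psi)\,d\fm(\psi)+o(1/R).$$
Now sum over the cells. For each choice of signs of the $\theta_j$ we have $dk\,d\theta=d|\xi|\,du$, and $2^{d-2}$ choices correspond to each sign of $\xi$. Therefore
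\begin{equation}\label{Means}
\sum_\fc m_\fc=\int f\,d\Pi+O(\eta)+o(1).
\end{equation}

\emph{Step 4. Replacing the factors one at a time.}
It remains to show that
\begin{equation}\label{Product}
\EXP\prod_\fc Y_\fc=\prod_\fc(1-m_\fc)+o(1).
\end{equation}
List all the scales $h_\fc$ and $h_\fc'$ in decreasing order, breaking ties arbitrarily. Start from the product $\prod(1-m_\fc)$ and go through the list. At $h_\fc$ replace the factor $1-m_\fc$ by $\bar Y_\fc$, and at $h'_\fc$ replace $\bar Y_\fc$ by $Y_\fc$. After $O(R)$ replacements we arrive at $\prod Y_\fc$. All factors lie in $[0,1]$. We show that each replacement changes the expectation by $o(1/R)$, uniformly.

Consider a replacement in the cell $\fc$ at scale $h$, and let $V$ be the new factor minus the old one. Then $|V|\le1_{\nu_\fc\ge1}+m_\fc$. Every other nonconstant factor is either $\bar Y_{\fc'}$ with $h_{\fc'}\ge h$, or $Y_{\fc'}$ with $h'_{\fc'}\ge h$. Call such a factor \emph{close} if its scale is at most $R^9h$. Since
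$$h_{\fc'}\asymp R\,\eps_2'^{\,2}\eps_3'\cdots\eps_d',\qquad h'_{\fc'}\asymp R\,\eps_2'\cdots\eps_d'/n,$$
there are $O(\Lambda^{d-2}\ln R)=o(R)$ close factors.

As in the Chen--Stein method \cite{AGG}, we first replace the close factors by $1$. A close factor differs from $1$ only if $\nu_{\fc'}\ge1$. So, by \eqref{TwoCells}, this changes the expectation of $V$ times the other factors by $o(R)\cdot O(R^{-2})=o(1/R)$.

Let $G$ be $\varrho$ times the product of the remaining factors with $\fc'\ne\fc$. By \eqref{Modulus}, a shift of any atom by at most $R^3h$ changes $G$ in $L^1$ by $O(R\cdot R^{-6}+R^3h)=O(R^{-4})$. Thus $G$ is $(i,h)$-regular for all $i$. By \eqref{Linearize}, up to an error $O(R^{-2})$, the integral $\int VG\,d\ba$ equals
$$\int(m_\fc-\bar F_\fc)G\,d\ba\quad\text{if }h=h_\fc,\qquad\qquad
\int(\bar F_\fc-F_\fc)G\,d\ba\quad\text{if }h=h'_\fc .$$
The first integral is $O(R^{-2})$ by Lemma \ref{LmDecor}(a) with $j=2$, and the second is $O(R^{-2})$ by Lemma \ref{LmDecor}(b). This proves \eqref{Product}.

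Since $m_\fc=O(1/R)$, we have $\prod(1-m_\fc)=\exp(-\sum m_\fc)+o(1)$. Combining this with \eqref{Means} and \eqref{Product}, and letting $\eta\to0$, we obtain \eqref{Laplace}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGG} R.~Arratia, L.~Goldstein, L.~Gordon, \emph{Two moments suffice for Poisson approximations: the Chen--Stein method}, Ann. Probab. 17 (1989), 9--25.

\bibitem{Be} J.~Beck, \emph{Probabilistic Diophantine approximation, I. Kronecker sequences}, Ann. of Math. 140 (1994).

\bibitem{BFG} M.~Bj\"orklund, R.~Fregoli, A.~Gorodnik, \emph{Central limit theorems in multiplicative Diophantine approximation}, arXiv:2601.13726.

\bibitem{DF1} D.~Dolgopyat, B.~Fayad, \emph{Limit theorems for toral translations}, Proc. Sympos. Pure Math. 89 (2015), arXiv:2006.11748.

\bibitem{DF2} D.~Dolgopyat, B.~Fayad, \emph{Deviations of ergodic sums for toral translations II. Boxes}, Publ. Math. IH\'ES 132 (2020), arXiv:1211.4323.

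\bibitem{DFe} D.~Dolgopyat, K.~Fernando, \emph{An error term in the Central Limit Theorem for sums of discrete random variables}, Int. Math. Res. Not. (2023).

\bibitem{FK} B.~Fayad, R.~Krikorian, \emph{Some questions around quasi-periodic dynamics}, Proc. ICM 2018, arXiv:1809.10375.

\bibitem{Ga} P.~Gallagher, \emph{Metric simultaneous Diophantine approximation}, J. London Math. Soc. 37 (1962), 387--390.

\bibitem{HL} G.~H.~Hardy, J.~E.~Littlewood, \emph{Some problems of Diophantine approximation: the lattice-points of a right-angled triangle}, Proc. London Math. Soc. 20 (1922), 15--36.

\bibitem{Ka} O.~Kallenberg, \emph{Random measures, theory and applications}, Springer, 2017.

\bibitem{Ke} H.~Kesten, \emph{Uniform distribution mod $1$}, Ann. of Math. 71 (1960), 445--471; part II, Acta Arith. 7 (1962), 355--380.

\bibitem{Ma} J.~Marklof, \emph{The $n$-point correlations between values of a linear form}, Ergodic Theory Dynam. Systems 20 (2000), 1127--1172.

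\bibitem{Sk} M.~M.~Skriganov, \emph{Integer points in a simplex and related Diophantine problems: Hardy--Littlewood asymptotics in higher dimensions}, arXiv:2605.14446.

\bibitem{Sp} D.~C.~Spencer, \emph{The lattice points of tetrahedra}, J. Math. Phys. (MIT) 21 (1942), 189--197.

\bibitem{Wu} H.~Wu, \emph{Almost sure bounds for discrepancies of linear forms on the circle}, arXiv:2111.14981.

\end{thebibliography}

\end{document}
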